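\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\LL}{{\cal L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{On sums of products in $\C[x]$ and in other rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

For a finite subset $S$ of a ring, write
$$
S.S\ :=\ \{st\ :\ s,t\in S\},\qquad S+S\ :=\ \{s+t\ :\ s,t\in S\},
$$
and let $aS$ be the dilate of $S$ by a ring element $a$. Erd\H os and
Szemer\'edi \cite{ES} conjectured that sets of integers satisfy
\begin{equation}\label{ESconj}
|S.S|+|S+S|\ \geq\ |S|^{2-o(1)}.
\end{equation}
Over the reals, Elekes \cite{elekes} obtained the exponent $5/4$ and Solymosi
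\cite{solymosi} the exponent $4/3$, which has since been raised slightly.
Nearly quadratic growth of $S+S$ was proved for sets with very few products
by Chang \cite{chang} in $\Z$, and by Croot and Hart \cite{CH} for monic
polynomials in $\C[x]$. Recently Bloom, Sawin, Schildkraut and Zhelezov
\cite{BSSZ} showed that (\ref{ESconj}) is false in $\R$, and in the fields
$\F_\ell((x))$ of Laurent series over a finite field.
\bigskip

The set $S.S+S.S$ contains a translate of $S.S$ and a dilate of $S+S$. So a
well-known weak form of (\ref{ESconj}) asks whether this one set always has
size $|S|^{2-o(1)}$. As far as we know, this has been open even for integers.
Iosevich, Roche-Newton and Rudnev \cite{IRR} obtained the exponent $19/12$
for real sets, and Rudnev and Stevens \cite{RS} improved it to $127/80$.

We prove the weak form, also in the fields where (\ref{ESconj}) fails. Call a
field {\it admissible} if it has characteristic $0$, or if only finitely many
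of its elements are algebraic over its prime field. In the second case the
constants in our theorems may depend on the number of such elements. The
rings $\Z$, $\C$, $\C[x]$ and $\F_\ell[x]$ all lie in admissible fields, and
$\F_\ell((x))$ is admissible.

\begin{theorem}\label{main}
For every $\eps>0$ there is $c>0$ such that every finite non-empty subset $S$
of an admissible field contains elements $a,b$ with
$$
|aS+bS|\ \geq\ c|S|^{2-\eps}.
$$
In particular, $|S.S+S.S|\geq c|S|^{2-\eps}$. The same holds for differences.
\end{theorem}

\noindent {\bf Remark 1.} The exponent $2$ is best possible, as
$S=\{1,\dots,n\}$ shows, and finite subfields show that some condition on the
field is needed. No factor can be dropped either: by Lavine \cite{lavine},
there are arbitrarily large real sets for which $|S.S+S|$ is smaller than
$|S|^2$ by a power. We do not prove (\ref{ESconj}) itself for $\Z$.
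\bigskip

\noindent {\bf Remark 2.} Applying the theorem $j$ times shows that, for
$k=2^j$, there are $\gg_{k,\eps}|S|^{k-\eps}$ distinct sums of $2^{k-1}$
products of $k$ elements of $S$. The exponent $k$ is again best possible.
Garaev and Konyagin \cite{GK} reach a given exponent with far fewer summands,
but with many more factors.
\bigskip

Theorem \ref{main} is the Cartesian product case of the distinct dot products
problem, which asks whether $n$ points in the plane determine $n^{1-o(1)}$
dot products. The Szemer\'edi--Trotter theorem gives $n^{2/3}$. The
improvements known to us have exponent a little above $2/3$ for dot products,
starting with Hanson, Roche-Newton and Senger \cite{HRS}, and near $9/13$ for
alternating forms \cite{IRR}. We settle this problem too, in a pinned form.

\begin{theorem}\label{dot}
For every $\eps>0$ there is $c>0$ with the following property. Let $F$ be an
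admissible field, let $\omega$ be a non-degenerate symmetric or alternating
bilinear form on $F^2$, and let $P\subseteq F^2$ be a set of $n$ points such
that $\omega$ is not identically zero on $P\times P$. Then some $p\in P$
satisfies
$$
|\{\omega(p,q)\ :\ q\in P\}|\ \geq\ cn^{1-\eps}.
$$
\end{theorem}

\noindent {\bf Remark.} The regular $n$-gon shows that the exponent $1$ is
best possible. For the dot product on $\R^2$, applying the theorem to the set
of exceptional points shows that all but $O_\eps(n^{1-\eps/2})$ points of $P$
determine at least $n^{1-\eps}$ values.
\bigskip

Both theorems come from a statement about two sets. Write
$[p,q]:=p_1q_2-p_2q_1$, and for $p\in P$ and $q\in Q$ put
\begin{align*}
r(p,q)\ &:=\ |\{q'\in Q\ :\ [p,q']=[p,q]\}|,\\
r'(p,q)\ &:=\ |\{p'\in P\ :\ [p',q]=[p,q]\}|.
\end{align*}

\begin{theorem}\label{fibres}
For every $\kappa>0$ there is $M$ with the following property. Let $F$ be an
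admissible field, and let $P,Q\subseteq F^2$ be finite non-empty sets with
$[p,q]\neq0$ for all $p\in P$ and $q\in Q$. Then
$$
\frac1{|P||Q|}\sum_{p\in P,\ q\in Q}\log\min\big(r(p,q),r'(p,q)\big)\ \leq\
\kappa\log(|P||Q|)+M.
$$
\end{theorem}

\noindent {\bf Remark.} The minimum is essential. If $Q$ is a large integer
grid and $P$ is a much smaller one, then $r$ is typically large.
\bigskip

Our strategy comes from OpenAI's proof of the weak pinned distance theorem
\cite{openai}, which we recall from memory. There one passes to an extremal
configuration over a number field, reads the product formula as an identity
for overlaps in nested partitions, and uses a variance estimate to show that
large fibres are equidistributed. We use no result of that paper. The
positivity behind such estimates is familiar from the equidistribution of
points of small height; see \cite{FRL}. Bilinear forms bring an additional
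difficulty. Each point may be rescaled by an arbitrary field element, and
these scalars can hide the prime factors of $[p,q]$. Lemmas \ref{expansion}
and \ref{small} deal with this.

We quote two classical results. The first is the product formula
\cite[Section 1.4]{BG}. In positive characteristic its absolute values come
from the prime divisors of a normal projective model.

\begin{theorem}\label{product}
Let $K$ be a number field, or a finitely generated field of positive
characteristic. There are absolute values $|\cdot|_v$ on $K$ and weights
$w_v>0$ such that each $a\in K^\times$ has $|a|_v=1$ for all but finitely many
$v$, and
$$
\sum_v w_v\log|a|_v\ =\ 0.
$$
For a number field, each $|\cdot|_v$ is non-archimedean or comes from an
embedding in $\C$, and at least one is of the second kind. In positive
characteristic all are non-archimedean, and an element with $|a|_v=1$ for all
$v$ is algebraic over the prime field.
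\end{theorem}

The second is Rado's centrepoint theorem \cite{rado}, which we use to
normalize points on a sphere as in \cite{MTTV}.

\begin{theorem}\label{centre}
For every finitely supported probability measure on $\R^3$ there is a point
$o$ such that each closed half-space containing $o$ has mass at least $1/4$.
\end{theorem}

\section{Proofs of Theorems \ref{main} and \ref{dot}}

We begin with Theorem \ref{dot}, and may assume that $n\geq4$. Let $V$ be the
largest number of values $\omega(p,q)$, $q\in P$, taken for a single $p\in P$.

Suppose first that a line $L$ through the origin contains at least $n/8$
non-zero points of $P$. If $\omega(p,\cdot)$ is non-zero on $L$ for some
$p\in P$, then $V\geq n/8$. Otherwise $P$ lies in the line $L^\perp$. This
forces $L^\perp=L$, so $\omega$ vanishes on $P\times P$, contrary to
hypothesis.

In the remaining case, each set $L\cup L^\perp$ contains fewer than $n/4$
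non-zero points of $P$. Since $L\mapsto L^\perp$ is an involution, we can
divide these sets into two groups to obtain $P_1,P_2\subseteq P$, each of
size at least $n/4$, with $\omega\neq0$ on $P_1\times P_2$. Write
$\omega(p,q)=[Ap,q]$ with $A$ invertible, and apply Theorem \ref{fibres} to
$AP_1$ and $P_2$.

For fixed $p$ there are at most $V$ values, so $r<|P_2|/(4V)$ for at most a
quarter of the pairs. In the same way $r'<|P_1|/(4V)$ for at most a quarter.
Hence $\min(r,r')\geq n/(16V)$ for at least half of the pairs, and
$$
\frac12\log\frac n{16V}\ \leq\ 2\kappa\log n+M.
$$
Taking $\kappa=\eps/4$ proves Theorem \ref{dot}.

For Theorem \ref{main}, we may assume that $|S|\geq2$, so that $P=S\times S$
spans the plane. Apply Theorem \ref{dot}, with $\eps/2$ in place of $\eps$, to
the form $p_1q_1\pm p_2q_2$. \hfill $\blacksquare$

\section{Proof of Theorem \ref{fibres}}

The plan is as follows. We pass to an extremal counterexample, and write
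$-\log|[p,q]|_v$ in terms of the measure of certain ``cells'' that contain the
directions of both $p$ and $q$. Extremality shows that cells containing few
points carry little weight. The product formula then forces large fibres to
be equidistributed among the remaining cells. Finally, equidistribution
forces the lengths of the vectors of $Q$ to be more widely spread than
extremality allows.

\subsection{An extremal counterexample}

We may assume that $\kappa<1$. Let $p\in P$ and $q\in Q$ be independent and
uniformly distributed, and put
$$
\varphi(p,q)\ :=\ \log\min(r,r'),\qquad
\Phi(P,Q)\ :=\ \E\varphi-\kappa\log(|P||Q|).
$$
If the theorem is false, there is a sequence of pairs $(P,Q)$ with
$\Phi(P,Q)\to\infty$. The field may vary, subject in positive characteristic
to a fixed bound on its number of algebraic elements. Replacing each pair by
a pair of subsets that maximizes $\Phi$, we may assume that
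\begin{equation}\label{max}
\Phi(P',Q')\ \leq\ \Phi(P,Q)\quad\text{for all non-empty }
P'\subseteq P,\ Q'\subseteq Q.
\end{equation}
On the left, $r$ and $r'$ are computed within $P'$ and $Q'$. From now on,
$o(\cdot)$ refers to this sequence, implied constants depend only on $\kappa$,
and we discard finitely many terms of the sequence whenever convenient. The
roles of $P$ and $Q$ are symmetric.

We may assume that the coordinates lie in a field $K$ as in Theorem
\ref{product}. In positive characteristic, take the field they generate. In
characteristic $0$, take the $\Q$-algebra they generate, and invert the values
$[p,q]$ together with all non-zero differences of coordinates and of these
values. By the Nullstellensatz this algebra has a homomorphism to a number
field, which preserves $|P|$, $|Q|$ and all equalities and inequalities among
$0$ and the values $[p,q]$.

Put
$$
N:=|P||Q|,\qquad t:=N^{\kappa/2},\qquad \zeta:=\frac1{\kappa^2t}.
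$$
Since $\varphi\leq\frac12\log N$, we have $N\to\infty$, and so
$\zeta\log N\to0$. A {\it direction} is a line through the origin. The {\it
fibre} of $(p,q)$ is the set of $q'$ counted by $r(p,q)$, and we call $p$ its
{\it pin}. Since $[p,q]\neq0$, the points of a fibre have distinct directions.

\begin{lemma}\label{degree}
For every $q_0\in Q$ we have $\E_p\,\varphi(p,q_0)\geq\E\varphi-1$, and
$\min(r,r')\geq t$ at $(p,q_0)$ for at least $\kappa|P|$ points $p$. No
direction contains more than $|Q|/(\kappa t)$ points of $Q$. The same holds
with $P$ and $Q$ exchanged.
\end{lemma}

\noindent {\bf Proof of the lemma.} Delete $q_0$. For each $p$, only the fibre
containing $q_0$ changes. If it had size $r$, the values of $\varphi$ at its
other points fall by at most $(r-1)\log\frac r{r-1}\leq1$ in total. By
(\ref{max}) the average of $\varphi$ does not increase, so
$$
|Q|\,\E\varphi-\E_p\,\varphi(p,q_0)-1\ \leq\ (|Q|-1)\,\E\varphi.
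$$
This is the first claim. As $\Phi\geq1$, it gives
$\E_p\,\varphi(p,q_0)\geq\kappa\log N$. The second claim follows because
$\varphi\leq\frac12\log N$.

If a direction contains $m$ points of $Q$, these lie in at least $\kappa m|P|$
pairs with $r\geq t$. For a fixed pin their fibres are disjoint, so there are
at most $|P||Q|/t$ such pairs. This gives the third claim.
\hfill $\blacksquare$

\begin{lemma}\label{expansion}
Let $q'$ be uniform in the fibre of $(p,q)$, and let $q''$ be an independent
copy of $q$. Then every function $f:Q\to\R$ satisfies
$$
\E|f(q)-f(q'')|\ \ll\ \E|f(q)-f(q')|.
$$
\end{lemma}

\noindent {\bf Proof of the lemma.} By integrating over level sets, it is
enough to treat the indicator function of a set $Q_1\subseteq Q$ of density
$a\in(0,1/2]$. Let $\lambda$ be the proportion of the fibre of $(p,q)$ that
lies in $Q_1$, and let $h$ be the binary entropy function. Replacing $Q$ by
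whichever of $Q_1$ and $Q\setminus Q_1$ contains $q$ leaves $r'$ unchanged, and
multiplies $r$ by $\lambda$ or $1-\lambda$. Therefore
$$
a\,\Phi(P,Q_1)+(1-a)\,\Phi(P,Q\setminus Q_1)\ \geq\
\Phi(P,Q)-\E h(\lambda)+\kappa h(a),
$$
and (\ref{max}) gives $\E h(\lambda)\geq\kappa h(a)$. Write
$\E\min(\lambda,1-\lambda)=za$, where $0<z\leq1$. By concavity,
$$
\kappa h(a)\ \leq\ h(za)\ \leq\ z\log(e/z)\cdot a\log(e/a)\ \leq\
3z\log(e/z)\,h(a),
$$
so $z\gg1$. The set $Q_1$ separates $q$ from $q'$ with probability
$2\E\lambda(1-\lambda)\geq za$, and it separates $q$ from $q''$ with
probability at most $2a$. \hfill $\blacksquare$

\subsection{A lemma about cells}

Let $Y$ be the set of directions of the points of $P\cup Q$. Let $\alpha$ and
$\beta$ be the distributions of the directions of $p$ and $q$, and put
$\mu:=(\alpha+\beta)/2$. The measures $\alpha$ and $\beta$ have disjoint
supports, and atoms of size at most $\zeta$. We say that a vector lies in a
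subset of $Y$ if its direction does. Put $\iota_v:=w_v$ if the place $v$ is
archimedean, and $\iota_v:=0$ otherwise.

\begin{lemma}\label{cells}
For each $v$ there are a function $b_v:P\cup Q\to\R$ and a measure on a family
of subsets of $Y$, called the cells at $v$, with the following properties.
Write $g_v(x,y)\in[0,\infty]$ for the measure of the set of cells containing
both $x$ and $y$, and for $T\geq0$ put
$$
B_v(x,T)\ :=\ \{y\in Y\ :\ g_v(x,y)\geq T\}.
$$
\begin{itemize}
\item[(a)] For non-parallel $x,y\in P\cup Q$,
$$
w_v\log|[x,y]|_v\ =\ b_v(x)+b_v(y)-g_v(x,y).
$$
For all but finitely many $v$, each term on the right is zero. Also
$g_v(x,x)=\infty$.
\item[(b)] Every cell $C$ has $\mu(C)\leq3/4$.
\item[(c)] $g_v(x,z)\geq\min(g_v(x,y),g_v(y,z))-\iota_v$ for all $x,y,z$.
\item[(d)] The set ${\cal C}_v(x,T)$ of cells that contain $x$ and some $y$
with $g_v(x,y)\leq T$ has measure at most $T+2\iota_v$.
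\item[(e)] The cells that contain $B_v(x,T)$ have measure at least
$T-7\iota_v$.
\item[(f)] Some $x\in Y$ has $\mu(B_v(x,1000\iota_v))\geq\eta_0$, where
$\eta_0>0$ is absolute.
\end{itemize}
\end{lemma}

\noindent {\bf Proof of the lemma.} Given a norm, put
$\delta(x,y):=|[x,y]|_v/(\|x\|\|y\|)$.
\medskip

{\it Non-archimedean places.} For the maximum norm, $\delta$ is an ultrametric
on $Y$ bounded by $1$. For each $\tau>0$, take the classes of the equivalence
relation $\delta<e^{-\tau}$, each with measure $w_v\,d\tau$. Then (a) holds
with $b_v(x)=w_v\log\|x\|$.

The classes with $\mu>1/2$ form a chain of finite measure, which is empty for
all but finitely many $v$. Replace each of them by its complement. Since
$$
(1-1_C(x))(1-1_C(y))\ =\ 1_C(x)1_C(y)+(\tfrac12-1_C(x))+(\tfrac12-1_C(y)),
$$
property (a) persists after a change in $b_v$, and now (b) holds. Any two
cells are still nested or disjoint. So, for fixed $x$, the sets of cells
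containing both $x$ and $y$ are nested as $y$ varies. This gives (c), (d) and
(e), while (f) is trivial.
\medskip

{\it Archimedean places.} A Hermitian norm of determinant $1$ on $\C^2$
identifies directions with points of the unit sphere in $\R^3$, in such a way
that $\delta=\sin(\theta/2)$ for points at angle $\theta$. Changing the norm
applies a M\"obius transformation. These transformations extend to projective
maps of the ball, and act transitively on its interior. The centrepoint of$\mu$ lies in the interior, because $\mu$ has atoms smaller than $1/4$. We
choose the norm so that it is the origin, and put $b_v(x)=w_v\log\|x\|$.

The cells are the intersections with $Y$ of the caps
$\{\xi:\xi\cdot n>\tanh\tau\}$, where $\tau>0$ and $n$ is a unit vector. They
carry the measure $4w_v\cosh^2\tau\,d\tau\,d\sigma(n)$, where $\sigma$ is the
uniform probability measure. Theorem \ref{centre} gives (b). For the other
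properties we may rescale so that $w_v=1$.

Property (a) is the Crofton formula of hyperbolic space, and can be checked
directly. Place $x,y$ on the equator at longitudes $\pm\theta/2$. Let $n$ have
colatitude $\chi$ and longitude $\psi\in[-\pi,\pi]$, and put
$k=\tanh\tau/\sin\chi$. The cap contains both points exactly when
$|\psi|+\theta/2<\pi/2$ and $k<\cos(|\psi|+\theta/2)$. After integrating out
$\chi$, the measure is
$$
\Big(\frac1\pi\int_0^\pi\frac{\sin^2\chi\,d\chi}{(1-k^2\sin^2\chi)^2}\Big)
\,dk\,d\psi\ =\ \frac{dk\,d\psi}{2(1-k^2)^{3/2}}.
$$
Hence $g_v(x,y)=\int_{\theta/2}^{\pi/2}\cot\psi\,d\psi=-\log\delta(x,y)$,
which is (a). Now (c) follows from the triangle inequality for $\delta$, and
(f) from the compactness of the sphere.

The caps containing $x$ have density $1+e^{-2\tau}$ in the variable $\tau$,
and their angular radius $\theta_\tau$ satisfies
$\sin\theta_\tau=1/\cosh\tau$. If such a cap contains $y$ with
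$\delta(x,y)\geq e^{-T}$, then $\cosh\tau\leq e^T$, so $\tau\leq T+\log2$.
This gives (d).

Finally, $B_v(x,T)$ lies within an angle $\theta'=\pi e^{-T}$ of $x$, and
$\theta_\tau\geq e^{-\tau}$. Among the caps with parameter $\tau$ that contain
$x$, the proportion containing $B_v(x,T)$ is therefore at least
$1-2\theta'/\theta_\tau\geq1-2\pi e^{\tau-T}$. Integrating over $0<\tau<T$
gives (e). \hfill $\blacksquare$

\subsection{Consequences of the product formula}

We write $\int$ for integration over the cells $C$ at all places together.
Inside an integral, $\alpha$ stands for $\alpha(C)$, and likewise for other
measures on $Y$. Put $g:=\sum_vg_v$ and $u:=\sum_vb_v$. By Theorem
\ref{product} and Lemma \ref{cells}(a),
\begin{equation}\label{additive}
g(x,y)\ =\ u(x)+u(y)\qquad\text{for non-parallel }x,y.
\end{equation}
In particular, $u(x)$ depends only on the direction of $x$. All our estimates
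will be relative to the quantity
$$
s\ :=\ \E\,g(p,q)\ =\ \int\alpha\beta.
$$
Note that the cells containing at least two directions have finite total
measure.

\begin{lemma}\label{energy}
Let $\rho$ and $\rho'$ be probability measures on the directions of $P$ and of
$Q$ respectively, with atoms at most $\zeta$. For every set $\cal A$ of cells
of finite measure,
$$
\int_{\cal A}(\rho^2+\rho'^2)\ \leq\ 2\int\rho\rho'
+\zeta\int_{\cal A}(\rho+\rho')+4\zeta s.
$$
\end{lemma}

\noindent {\bf Proof of the lemma.} First we check that $u\geq-s$. If
$u(y_0)<0$, then (\ref{additive}) gives $u(y)\geq|u(y_0)|$ for every other
direction, and so $s=\E u(p)+\E u(q)\geq(2-2\zeta)|u(y_0)|\geq|u(y_0)|$. It
follows that
\begin{align*}
\int_{\cal A}(\rho^2-\zeta\rho)\ &\leq\ \sum_{y\neq y'}\rho(y)\rho(y')g(y,y')
\ =\ 2\sum_y\rho(y)(1-\rho(y))u(y)\\
&\leq\ 2\sum_y\rho(y)u(y)+2\zeta s.
\end{align*}
Add the same inequality for $\rho'$. Since the two supports are disjoint,
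(\ref{additive}) gives $\int\rho\rho'=\sum_y(\rho(y)+\rho'(y))u(y)$.
\hfill $\blacksquare$
\bigskip

Apply the lemma to $\alpha$ and $\beta$, on the cells with
$\alpha+\beta\geq4\zeta$. For these cells
$\zeta(\alpha+\beta)\leq(\alpha^2+\beta^2)/2$, so
\begin{equation}\label{second}
\int_{\alpha+\beta\geq4\zeta}(\alpha^2+\beta^2)\ \leq\ 5s.
\end{equation}
By (e) and (f), the cells at $v$ with $\mu\geq\eta_0$ have measure at least
$\iota_v$. Hence (\ref{second}) gives
\begin{equation}\label{arch}
\sum_v\iota_v\ \ll\ s.
\end{equation}

In characteristic $0$ this shows that $s>0$. Suppose that $s=0$ in positive
characteristic. By (\ref{additive}), $u$ takes a single value $u_0$ on $P$ and
the value $-u_0$ on $Q$. Each set has at least two directions and $g\geq0$, so
$u_0=0$, and every $g_v$ vanishes on distinct directions. By (a), the
cross-ratio of any four distinct directions then has absolute value $1$ at
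every place, and so is algebraic. This bounds $|Y|$, contradicting $|Y|\geq t$.
Thus $s>0$ in all cases.

By (a), any two points $q,q'$ of a fibre with pin $p$ satisfy
\begin{equation}\label{fibre}
b_v(q)-g_v(p,q)\ =\ b_v(q')-g_v(p,q').
\end{equation}
Choose $z_v\in\R$ to minimize $m_v:=\E|b_v(q)-z_v|$. In Lemma \ref{expansion}
the pair $(p,q')$ has the same distribution as $(p,q)$, so that lemma and
(\ref{fibre}) give $m_v\ll\E g_v(p,q)$. Therefore
\begin{equation}\label{spread}
\sum_vm_v\ \ll\ s.
\end{equation}
This is the bound on the spread of lengths that we will contradict.

\subsection{A lemma about small cells}

Let $\nu$ be the distribution of the directions in the fibre of $(p,q)$. Let
$\nu'$ be the distribution of the directions of the points $p'$ counted by
$r'(p,q)$.

\begin{lemma}\label{small}
We have $\displaystyle\int\alpha\beta\log\frac1{\alpha\beta}\ \ll\ s$.
\end{lemma}

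\noindent {\bf Proof of the lemma.} Define a probability distribution on
tuples $(p,q,v,C)$ by
$$
\E^*X\ :=\ \frac1s\,\E\int1_C(p)1_C(q)\,X.
$$
We must show that $\E^*\log(1/\alpha\beta)\ll1$.

Given the cell $C$, the pair $(p,q)$ is uniform on $(P\cap C)\times(Q\cap C)$.
Passing to these subsets multiplies $r$ by $\nu(C)$ and $r'$ by $\nu'(C)$. So
(\ref{max}) gives
$$
\E^*\big(\varphi+\log\nu+\log\nu'\big)\ \leq\
\E\varphi+\kappa\,\E^*\log(\alpha\beta).
$$
The pair $(p,q)$ has density $(u(p)+u(q))/s$ under $\E^*$. With
$u_0=\min_{p\in P}u(p)$, this density is the sum of the non-negative functions
$(u(p)-u_0)/s$ and $(u(q)+u_0)/s$, each of one variable. Lemma \ref{degree}
therefore gives $\E^*\varphi\geq\E\varphi-1$. Hence
$$
\kappa\,\E^*\log\frac1{\alpha\beta}\ \leq\
1+\E^*\log\frac1\nu+\E^*\log\frac1{\nu'}.
$$
By symmetry it remains to show that $\E^*\log(1/\nu)\ll1$.

Put
$$
T_v\ :=\ |b_v(q)-g_v(p,q)-z_v|,\qquad T_v'\ :=\ |b_v(q)-z_v|.
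$$
By (\ref{fibre}), $T_v$ depends only on the pin and the fibre, while $T_v'$
depends only on $q$. By (\ref{spread}), $\sum_v\E(T_v+T_v')\ll s$. Since
$g_v(p,q)\leq2\max(T_v,T_v')$, every cell containing $p$ and $q$ satisfies at
least one of the conditions
$$
A:\ \ C\in{\cal C}_v(p,2T_v),\qquad\qquad A':\ \ C\in{\cal C}_v(q,2T_v').
$$
For $A$, average first over the points $q$ of a fibre. For $A'$, average first
over $p$. Using (d) and (\ref{arch}), we get
\begin{align*}
\E^*\frac{1_A}\nu\ &\leq\ \frac1s\sum_v\E(2T_v+2\iota_v)\ \ll\ 1,\\
\E^*\frac{1_{A'}}\alpha\ &\leq\ \frac1s\sum_v\E(2T_v'+2\iota_v)\ \ll\ 1.
\end{align*}
The first bound shows that the event $A$ contributes $O(1)$ to
$\E^*\log(1/\nu)$.

On the part of $A'$ where $\alpha+\beta\geq4\zeta$, use
$$
\log\frac1\nu\ \leq\ \frac\beta\nu+\frac\alpha\beta+\frac1\alpha.
$$
Averaging within fibres gives $\E^*(\beta/\nu)\leq s^{-1}\int\alpha\beta=1$.
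The second term contributes at most $5$, by (\ref{second}), and the third has
just been bounded.

On the rest of $A'$ we have $\alpha<4\zeta$, so this event has probability at
most $4\zeta\,\E^*(1_{A'}/\alpha)\ll\zeta$. As $\log(1/\nu)\leq\log N$, it
contributes $o(1)$. \hfill $\blacksquare$
\bigskip

For fixed $0<\eta<1/2$, let $\LL_\eta$ be the set of cells with
$\mu(C)\geq\eta$. Outside $\LL_\eta$ we have $\alpha\beta<\eta^2$. So
(\ref{second}) and Lemma \ref{small} give
\begin{equation}\label{tight}
\int_{\LL_\eta}1\ \leq\ \frac{3s}{\eta^2},\qquad
\int_{C\notin\LL_\eta}\alpha\beta\ \ll\ \frac s{\log(1/\eta)}.
\end{equation}

\subsection{Equidistribution of the large fibres}

Let $\Prob'$ and $\E'$ denote probability and expectation conditional on the
event $r(p,q)\geq t$. By Lemma \ref{degree}, this event has probability at
least $\kappa$, even when $q$ is fixed. Under $\Prob'$ we have two facts.
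\begin{itemize}
\item Given the pin and the fibre, $q$ is uniform in the fibre. Its direction
has distribution $\nu$, with atoms at most $1/t\leq\zeta$.
\item Given $q$, the direction of $p$ has a distribution
$\rho_q\leq\alpha/\kappa$, with atoms at most $1/(\kappa^2t)=\zeta$.
\end{itemize}
For $C\subseteq Y$, put
$$
e(C)\ :=\ \E'|\nu(C)-\mu(C)|+\E'|\rho_q(C)-\mu(C)|.
$$
This does not change when $C$ is replaced by its complement.

\begin{lemma}\label{equi}
For each fixed $\eta$, we have $\int_{\LL_\eta}e(C)=o(s)$.
\end{lemma}

\noindent {\bf Proof of the lemma.} Fix $\eta'<\eta$, and take
${\cal A}=\LL_{\eta'}$ in Lemma \ref{energy}. Subtracting
$2\int_{\cal A}\rho\rho'$ and using (\ref{tight}), we find
$$
\int_{\LL_\eta}(\rho-\rho')^2\ \leq\ 2\int_{C\notin\LL_{\eta'}}\rho\rho'+o(s),
$$
uniformly in $\rho$ and $\rho'$. Apply this to the pairs $(\alpha,\beta)$,
$(\rho_q,\beta)$ and $(\alpha,\nu)$, and take expectations. Since
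$\rho_q\leq\alpha/\kappa$ and $\E'\nu\leq\beta/\kappa$, we obtain
$$
\int_{\LL_\eta}\Big((\alpha-\beta)^2+\E'(\rho_q-\beta)^2+\E'(\nu-\alpha)^2\Big)
\ \ll\ \frac s{\log(1/\eta')}+o(s).
$$
As $\eta'$ is arbitrary, the left side is $o(s)$. The lemma follows from the
Cauchy--Schwarz inequality and the first bound in (\ref{tight}).
\hfill $\blacksquare$

\subsection{Conclusion of the proof of Theorem \ref{fibres}}

By (\ref{tight}), we can fix $\eta\leq\eta_0$, depending only on $\kappa$,
such that $\int_{\LL_\eta}\alpha\beta\geq s/2$. For each $v$, let $\Delta_v$
be the largest $T\geq0$ such that $\mu(B_v(x,T))\geq\eta$ for some $x\in Y$.
It is finite because the atoms of $\mu$ are smaller than $\eta$. By (f),
$\Delta_v\geq1000\iota_v$.

A cell of $\LL_\eta$ at $v$ that contains $p$ must belong to
${\cal C}_v(p,\Delta_v)$, by the maximality of $\Delta_v$. So (d) gives
\begin{equation}\label{deep}
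\frac s2\ \leq\ \int_{\LL_\eta}\alpha\ \leq\ \sum_v(\Delta_v+2\iota_v)\ \leq\
2\sum_v\Delta_v.
\end{equation}

Fix $v$ with $\Delta_v>0$, fix $x$ with $\mu(B_v(x,\Delta_v))\geq\eta$, and
drop the subscript $v$ from $\Delta,\iota,b,g$ and $B$. By (d) and (e), the
cells $D$ with
$$
B(x,\Delta)\ \subseteq\ D\ \subseteq\ B(x,3\Delta/4)
$$
have measure at least $\Delta/4-9\iota\geq\Delta/5$. By (e), so do the cells
$D'\supseteq B(x,\Delta/4)$. All of these cells lie in $\LL_\eta$. Choose $D$
and $D'$ to minimize $e_v:=e(D)+e(D')$. Then $\Delta_ve_v$ is at most $10$
times the contribution of $v$ to $\int_{\LL_\eta}e$, so by Lemma \ref{equi}
\begin{equation}\label{errors}
\sum_{v:\ \Delta_v>0}\Delta_ve_v\ =\ o(s).
\end{equation}

Put $Y_1:=D$, $Y_2:=Y\setminus D'$ and $\mu_i:=\mu(Y_i)$. We have
$\mu_1\geq\eta$, and $\mu_2\geq1/4$ by (b). By (c),
$$
g\geq3\Delta/4-\iota\ \ \text{on }Y_1\times Y_1,\qquad
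g\leq\Delta/4+\iota\ \ \text{on }Y_1\times Y_2.
$$
Suppose that $q_1\in Y_1$ and $q_2\in Y_2$ lie in a common fibre with pin $p$.
By (\ref{fibre}), $b(q_1)-b(q_2)=g(p,q_1)-g(p,q_2)$, and so
\begin{align}
b(q_1)-b(q_2)\ &\geq\ 0.4\Delta\qquad\text{if }p\in Y_1,\label{up}\\
b(q_1)-b(q_2)\ &\leq\ 0.3\Delta\qquad\text{if }p\in Y_2.\label{down}
\end{align}
Thus moving from $Y_2$ to $Y_1$ with a pin in $Y_1$, and back with a pin in
$Y_2$, raises $b$ by at least $\Delta/10$. We show that this round trip almost
preserves probability.

For $z\in\R$ and $i,j\in\{1,2\}$, put
\begin{align*}
H_j(z)\ &:=\ \Prob'(q\in Y_j,\ b(q)>z)/\mu_j,\\
H_{ij}(z)\ &:=\ \Prob'(p\in Y_i,\ q\in Y_j,\ b(q)>z)/(\mu_i\mu_j).
\end{align*}
Conditioning on $q$, and using $\E'|\rho_q(Y_i)-\mu_i|\leq e_v$, we get
\begin{equation}\label{switch}
H_{ij}(z)\ =\ H_j(z)+O(e_v).
\end{equation}
Let $W$ be the event that $p\in Y_1$ and the fibre of $(p,q)$ contains some
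$q_2\in Y_2$ with $b(q_2)>z$. It depends only on the pin and the fibre. On $W$,
(\ref{up}) shows that every point of the fibre in $Y_1$ has $b>z+0.4\Delta$.
Since $\E'|\nu(Y_j)-\mu_j|\leq e_v$ for $j=1,2$,
$$
H_{12}(z)\ \leq\ \frac{\E'[1_W\nu(Y_2)]}{\mu_1\mu_2}\ =\
\frac{\E'[1_W\nu(Y_1)]}{\mu_1^2}+O(e_v)\ \leq\ H_{11}(z+0.4\Delta)+O(e_v).
$$
The same argument, with pins in $Y_2$ and with (\ref{down}) in place of
(\ref{up}), gives
$$
H_{21}(z+0.4\Delta)\ \leq\ H_{22}(z+0.1\Delta)+O(e_v).
$$
Combining these with (\ref{switch}) gives
$H_2(z)\leq H_2(z+\Delta/10)+O(e_v)$. In other words, for every $z$,
$$
\Prob'\big(q\in Y_2,\ z<b(q)\leq z+\Delta/10\big)\ \ll\ e_v.
$$

Let $J$ be a positive integer, and cover $(z_v-J\Delta,z_v+J\Delta]$ by $20J$
such intervals. By Markov's inequality,
$$
\frac14-e_v\ \leq\ \Prob'(q\in Y_2)\ \leq\ O(Je_v)+\frac{m_v}{\kappa J\Delta}.
$$
Hence $\Delta_v\ll J\Delta_ve_v+m_v/J$. Summing over $v$, and using
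(\ref{deep}), (\ref{errors}) and (\ref{spread}), we arrive at
$$
s\ \ll\ J\cdot o(s)+\frac sJ,
$$
with an implied constant independent of $J$. Since $s>0$, this is false for a
sufficiently large fixed $J$ and all late terms of the sequence. This
contradiction proves Theorem \ref{fibres}, and with it Theorems \ref{main} and
\ref{dot}. \hfill $\blacksquare$

\end{document}
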